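\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\0}{\varnothing}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gL}{\Lambda}
\newcommand{\gG}{\Gamma}
\newcommand{\gD}{\Delta}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pb}{\bar{p}}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{On the Solution Space of a Random Subsystem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
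\maketitle

\begin{abstract}
Take a system of homogeneous linear equations, each having $k$ terms with
coefficients $\pm1$. Reveal the variables in random order, and keep an equation
once all its variables have appeared. We prove that if the system is locally
testable and strictly balanced, then with high probability, whenever every
revealed variable lies in a kept equation, every solution of the kept equations,
in any abelian group, extends uniquely to a solution of the whole system.
Just past this threshold the random subsystem is itself locally testable.
In particular, for a strictly $r$-balanced $r$-graph $H$ with at least three
edges, the copies of $H$ in the random $r$-graph process generate over $\Z$
everything that divisibility permits as soon as they cover its edges.
For graphs, reduction mod 2 gives a conjecture of Dubroff and Kahn.
We also answer, in the negative, their question about unbalanced $H$.
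\end{abstract}

\section{Introduction}\label{Intro}

For theorems of Tur\'an and Szemer\'edi type, the passage from a complete
structure to a sparse random part of it is governed by general principles
\cite{CG,Schacht,BMS,ST}: a robust form of the dense theorem, together with
bounds on codegrees, yields the random one. Statements of linear algebra, such as
``the triangles span the cycle space,'' have instead been transferred one family
at a time. Here we prove a general principle for such statements, and it finds
the exact moment at which they become true.

\medskip
The motivating example is the following. For graphs $H$ and $G$, let
$\mathcal{C}_H(G)$ be the subspace of $\mathbb{F}_2^{E(G)}$ spanned by the
copies of $H$ in $G$. For $G\sub K_n$, write $G\in\mathcal{T}_H$ if this is as
large as it could be, that is, equal to
$\mathcal{C}_H(K_n)\cap \mathbb{F}_2^{E(G)}$; and write $G\in\mathcal{Q}_H$ if
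every edge of $G$ is in a copy of $H$. The statement
\begin{equation}\label{known}
\max_p\,\Pr(G_{n,p}\in\mathcal{Q}_H\sm\mathcal{T}_H)\to0
\end{equation}
was proved for triangles by DeMarco, Hamm and Kahn \cite{DHK}, for odd cycles by
Baron and Kahn \cite{BK}, and for strictly 2-balanced $H$ by Dubroff and Kahn
\cite{DK}. Dually, $G\in \mathcal{T}_H$ says that each
$f:E(G)\to\mathbb{F}_2$ that sums to zero on the copies of $H$ in $G$ extends to
such a function on $K_n$. We will see that in this form \eqref{known} depends
neither on graphs, nor on symmetry, nor on $\mathbb{F}_2$.

\medskip
Let $R$ be $\Z$ or a field, and fix $k\geq2$ and $K\geq1$. A \emph{system} on a
set $X$ of $N$ \emph{variables} is a $k$-uniform hypergraph $\HH$ on $X$, of
minimum degree $D\geq1$, in which each edge $e$ carries between 1 and $K$
equations $\sum_{x\in e}a_xf(x)=0$ whose coefficients are units of $R$.

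By a \emph{function on} $S\sub X$ we mean a map $f$ from $S$ to an arbitrary
$R$-module $\gG$ (so to any abelian group if $R=\Z$). It \emph{violates} an edge
$e\sub S$ if it fails one of the equations on $e$, and $\viol(f)$ is the number
of edges it violates. If $\viol(f)=0$ then $f$ is a \emph{solution on} $S$.
Solutions on $X$ are \emph{global}, and
\[
\dist(f)=\min\big\{|\{x\in S:f(x)\neq g(x)\}|:\ g:X\to\gG
\text{ a global solution}\big\}.
\]
Call $S$ \emph{faithful} if every solution on $S$ extends to exactly one global
solution.

Our dense hypothesis is local testability (in topological language, cocycle
expansion): the system is $K$-\emph{testable} if
\begin{equation}\label{testable}
D\cdot\dist(f)\leq K\viol(f)\quad\text{for every function $f$ on $X$.}
\end{equation}
The codegree hypotheses are the usual ones (cf.\ \cite{BMS,ST,BB}). With $\gD_j$
the maximum number of edges containing a $j$-set, the system is
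$(K,\tau)$-\emph{bounded} if $\gD_j\leq K\tau^{j-1}D$ for all $j\in[k]$. It is
\emph{strictly balanced} if $k\geq3$ and, for $\tau=D^{-1/(k-1)}$ and some fixed
$\gamma\in(0,1)$,
\begin{equation}\label{balanced}
\gD_1\leq KD\quad\text{and}\quad \gD_j\leq N^{-\gamma}\tau^{j-1}D
\quad(2\leq j\leq k-1).
\end{equation}

Let $\lambda_x$ ($x\in X$) be independent and uniform on $[0,1]$, and set
$X_p=\{x:\lambda_x\leq p\}$. As $p$ increases this adds the variables in random
order. A variable is \emph{isolated} in $S$ if it belongs to $S$ but to no edge
contained in $S$. Set
\[
\gL(p)=Dp^{k-1},\qquad \gL_x(p)=d(x)p^{k-1},
\]
where $d(x)$ is the degree of $x$. For a strictly balanced system define $p^*$ by
\begin{equation}\label{pstar}
\tau\sum_{x\in X}\exp[-\gL_x(p^*)]=1;
\end{equation}
thus $p^*=\tau(\log (N\tau))^{1/(k-1)}$ when $\HH$ is regular. This is where the
isolated variables disappear:

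\begin{lemma}\label{Liso}
For a strictly balanced system and fixed $\zeta\in(0,1)$,
w.h.p.\footnote{With high probability: with probability tending to 1 as
$N\to\infty$.} $X_p$ is empty or has an isolated variable for all
$p\leq(1-\zeta)p^*$, and has no isolated variable for all $p\geq(1+\zeta)p^*$.
\end{lemma}

Our main result says that there is no other obstruction.

\begin{thm}\label{Tmain}
For a $K$-testable, strictly balanced system, w.h.p.\ the following holds for all
$p$: if $X_p$ is nonempty and has no isolated variable, then $X_p$ is faithful.
\end{thm}

\noindent
Note that a single likely event covers all $p$ and all modules $\gG$.
Theorem~\ref{Tmain} is immediate from Lemma~\ref{Liso} and part (a) of the next
statement.

\begin{thm}\label{Tprecise}
Consider a $K$-testable, strictly balanced system.

\smallskip\noindent
{\rm(a)} There is a fixed $\eta>0$ such that w.h.p., for all
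$p\geq(1-\eta)p^*$, each solution on $X_p$ agrees at all non-isolated variables
with exactly one global solution.

\smallskip\noindent
{\rm(b)} For each fixed $\zeta>0$ there is a $C$ such that if
$p\geq(1+\zeta)p^*$, then w.h.p.
\begin{equation}\label{inherit}
\gL(p)\dist(f)\leq C\viol(f)\quad\text{for every function $f$ on $X_p$.}
\end{equation}
\end{thm}

\noindent
By the uniqueness in (a), in that range a function supported at one isolated
variable is a solution that does \emph{not} extend. Part (b) is the sparse
analogue of \eqref{testable}, and at the cost of a logarithm it needs no balance
at all:

\begin{thm}\label{Tgeneral}
For all $k\geq 2$ and $K$ there is a $C$ such that, for a $K$-testable,
$(K,\tau)$-bounded system and $p\geq C\tau\log N$, \eqref{inherit} holds w.h.p.
\end{thm}

\medskip
We give three applications, all with $R=\Z$. For the first, let $H$ be a fixed
$r$-graph with at least two edges and no isolated vertices. For $0\leq j\leq r$
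let $c_j$ be the greatest common divisor of the degrees of the $j$-subsets of
$V(H)$. An integer vector $a$ indexed by $\binom{[n]}{r}$ is
$H$-\emph{divisible} if $c_{|J|}$ divides $\deg_J(a):=\sum_{x\supseteq J}a_x$
whenever $|J|\leq r$. Wilson \cite{Wilson} showed that for large $n$ these
vectors are exactly the integer combinations of copies of $H$. Say an $r$-graph
$G$ on $[n]$ is $H$-\emph{complete} if each $H$-divisible vector supported on
$G$ is an integer combination of copies of $H$ \emph{in $G$}. Set
\[
m_r(H)=\max\{(e_F-1)/(v_F-r):F\sub H,\ e_F\geq2\},
\]
and call $H$ \emph{strictly $r$-balanced} if only $F=H$ attains the maximum.

\begin{cor}\label{CH}
If $H$ is strictly $r$-balanced and has at least three edges, then w.h.p.\ every
$r$-graph of the random $r$-graph process on $[n]$ whose edges are covered by its
copies of $H$ is $H$-complete, and for $r=2$ also lies in $\mathcal{T}_H$.
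For any $H$ there is a $C$ such that the random $r$-graph with edge probability
$p\geq Cn^{-1/m_r(H)}\log n$ is w.h.p.\ $H$-complete.
\end{cor}

\noindent
The assertion about $\mathcal{T}_H$ is the hitting time form of \eqref{known}
conjectured by Dubroff and Kahn \cite[Conjecture 1.5]{DK} (apart from the cases
with $e_H=2$).

Next, for $S\sub\binom{[n]}{d+1}$ let $Y(S)$ be the complex with full
$(d-1)$-skeleton, $d$-faces $S$, and every $(d+1)$-face whose boundary is present.

\begin{cor}\label{Chom}
Fix $d\geq1$ and let $X=\binom{[n]}{d+1}$. W.h.p.\ $H_d(Y(X_p);\Z)=0$ for every
$p$ at which each $d$-face of $Y(X_p)$ lies in a $(d+1)$-face.
\end{cor}

\noindent
For $d=1$ this is the first homology of the random clique complex. Its sharp
threshold was found over $\mathbb{F}_2$ in \cite{DHK} and over $\mathbb{Q}$ by
Kahle \cite{Kahle}; over $\Z$, Mehta \cite{Mehta} proved vanishing for
$p\geq n^{-1/2+\eps}$. Since the fundamental group survives until
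$p=n^{-1/3+o(1)}$ \cite{Babson}, our theorems cannot be extended to all
nonabelian groups.

Finally, let $X$ be an abelian group of order $N$. A \emph{cube} is a family
$(x+\omega\cdot h:\omega\in\{0,1\}^{d+1})$ with $x\in X$ and $h\in X^{d+1}$, and
is \emph{proper} if its points are distinct. A function \emph{kills} the cube if
$\sum_\omega(-1)^{|\omega|}f(x+\omega\cdot h)=0$, and is a \emph{polynomial of
degree at most $d$} if it kills all cubes.

\begin{cor}\label{Cpoly}
Fix $d\geq1$. W.h.p., whenever $X_p$ is a nonempty union of proper cubes, each
map from $X_p$ to an abelian group that kills the proper cubes in $X_p$ extends
uniquely to a polynomial of degree at most $d$ on $X$.
\end{cor}

\noindent
For $d=1$ (Freiman homomorphisms), Conlon and Gowers \cite{CGF} determined the
threshold up to a constant factor.

\medskip
What if $H$ is not balanced? Baron and Kahn asked whether \eqref{known} holds for
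all graphs $H$ once one adds to $\mathcal{Q}_H$ the condition $\mathcal{R}_H$:
if $H$ has a vertex of odd degree, then each vertex of $G$ has odd degree in some
copy of $H$. Dubroff and Kahn gave a counterexample, and asked
\cite[Question 1.8]{DK} whether it is enough to add also $\mathcal{S}_H$: no two
edges of $G$ lie in exactly the same copies of $H$. It is not.

\begin{prop}\label{Pcounter}
There are a graph $H$ and $p=p(n)$ such that w.h.p.\
$G_{n,p}\in(\mathcal{Q}_H\cap\mathcal{R}_H\cap\mathcal{S}_H)\sm\mathcal{T}_H$.
\end{prop}

\noindent
For unbalanced $H$ we do not determine the threshold, and have only the upper
bound in Corollary~\ref{CH}.

Several earlier ideas enter the proofs. From \cite{DHK,BK} we take the device of
fixing one counterexample for each random set and then viewing a subsample in two
ways. Decoding by local rules goes back to Blum, Luby and Rubinfeld \cite{BLR},
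and the passage to a minimal, connected counterexample to Linial and Meshulam
\cite{LM}. Recording only a small part of that counterexample is in the spirit of
\cite{Sap,BMS,ST}. Hadamard's inequality is used to handle all primes at once by
Hoffman, Kahle and Paquette \cite{HKP}. Random restrictions of particular locally
testable codes were studied by Goldreich and Sudan \cite{GS} and by Kaufman and
Sudan \cite{KS}. We do not use containers or any earlier transference theorem.

\bigskip\noindent\textbf{\emph{Outline.}}
Section~\ref{Main} states the three lemmas on which Theorems~\ref{Tprecise} and
\ref{Tgeneral} rest, and Section~\ref{Tools} collects tools.
Section~\ref{Simple} proves Lemma~\ref{Liso} and deduces
Theorem~\ref{Tprecise}. The central argument is in Section~\ref{PCore}. It is
applied in Section~\ref{PGeneral} to prove Theorem~\ref{Tgeneral} and, after some
preparation in Section~\ref{PHost}, again in Section~\ref{PSecond}.
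Sections~\ref{PCors} and \ref{PCounter} prove the corollaries and
Proposition~\ref{Pcounter}.

\bigskip\noindent\textbf{\emph{Usage.}}
The \emph{link} of $x$ is $\{e\sm\{x\}:x\in e\in\HH\}$. For any $x\in X$ and
$S\sub X$, $d_S(x)$ is the number of members of the link contained in $S$. We
write $d(x,y)$ for the number of edges containing both $x$ and $y$, and
$S_\theta$ for a random subset of $S$ containing each element independently with
probability $\theta$. Unless stated otherwise, constants depend only on $k$, $K$,
$\gamma$ and other quantities declared fixed. Logarithms are natural, and $N$ is
assumed large.

\section{Main points for the Proof of Theorem~\ref{Tprecise}}\label{Main}

\subsection{Solution space basics}

Since coefficients are units,
\begin{equation}\label{once}
\text{an edge containing exactly one element of $\supp f$ is violated by $f$.}
\end{equation}
Call $f$ \emph{reduced} if $|\supp f|=\dist(f)$. Subtracting a global solution
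changes neither $\viol$ nor $\dist$, so in proving \eqref{inherit} we need only
consider reduced functions. A reduced function remains reduced if we change some
of its values to zero (by the triangle inequality), or extend it by zero to a
larger set.

Write $\langle S\rangle$ for the submodule of $R^S$ spanned by the coefficient
vectors of the equations on edges contained in $S$.

\begin{prop}\label{Pdual}
If every solution on $S$ extends to a global solution, then
$\langle S\rangle=\langle X\rangle\cap R^S$.
\end{prop}

\begin{proof}
The natural map $S\to R^S/\langle S\rangle$ is a solution on $S$. An extension of
it is a homomorphism on $R^X$ that kills $\langle X\rangle$ and whose kernel meets
$R^S$ in $\langle S\rangle$.
\end{proof}

\subsection{Structure of the proof}

The next lemma is the main point. It rules out reduced functions with few
violations, provided they can be decoded from a sparse subsample and there are not
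too many possibilities for the subsampled support.

\begin{lemma}\label{Lcore}
For all $k\geq2$ and $K$ there is an $\eps>0$ with the following property.
Consider a $K$-testable, $(K,p)$-bounded system with at most $N$ variables and
$\gD_2\log N\leq\eps pD$, and set $\gL=\gL(p)$. Let $\alpha\in(0,1]$ and
$0<\theta\leq\eps/\log(3D)$, let $b$ be a positive integer, and let $\F$ be a
family of at most $e^{\eps b}$ subsets of $X$. Call $S\sub X$ \emph{bad} if there
is a reduced function $f$ on $S$, with support $B$ of size $b$, such that
\begin{itemize}
\item[\rm(a)] $\viol(f)\leq\alpha\eps\gL b$;
\item[\rm(b)] $\Pr(d_{S_\theta}(x)<\alpha\gL\theta^{k-1})\leq\eps$ for each
$x\in B$;
\item[\rm(c)] $\Pr(B_\theta\in\F)\geq3/4$.
\end{itemize}
Then $\Pr(X_p\text{ is bad})\leq6e^{-\eps b}+2N^{-15}$.
\end{lemma}

Taking $\F$ to consist of all small sets forces $\theta=O(1/\log N)$, and this
gives Theorem~\ref{Tgeneral}. At $p^*$ we cannot afford so sparse a subsample.
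But the conclusion of Theorem~\ref{Tgeneral} has the same form as its hypothesis,
so we may sample twice. For a strictly balanced system set
\[
\pb=\tau\log^3N,\qquad Z=X_{\pb}.
\]
Two distinct elements of $Z$ are \emph{adjacent} if some edge contained in $Z$
contains both. A subset of $Z$ is \emph{scattered} if no two of its elements are
adjacent or have a common neighbor.

\begin{lemma}\label{Lhost}
For a $K$-testable, strictly balanced system there is a fixed $L\geq 1$ such that
w.h.p.
\begin{itemize}
\item[\rm(Z1)] $d_Z(x)\geq2^{-k}\gL(\pb)$ for all $x\in X$, and
$d_Z(x)\leq L\gL(\pb)$ for all $x\in Z$;
\item[\rm(Z2)] any two variables lie together in at most $L$ edges contained in $Z$;
\item[\rm(Z3)] each $B\sub Z$ with $|B|\leq\sqrt{\log N}$ contains at most $L|B|$
adjacent pairs;
\item[\rm(Z4)] $\gL(\pb)\dist(f)\leq L\viol(f)$ for every function $f$ on $Z$.
\end{itemize}
\end{lemma}

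Thus $Z$ carries a testable system with polylogarithmic degrees. Such a system has
few connected sets, which allows a much smaller $\F$ in Lemma~\ref{Lcore}.

\begin{lemma}\label{Lsecond}
For each fixed $\alpha\in(0,1)$ there is a fixed $\delta>0$ with the following
property. Fix $Z$ satisfying {\rm(Z1)--(Z4)}, and $p\leq\pb$ with
$\gL:=\gL(p)\geq\alpha\log N$, and let $S=Z_{p/\pb}$. With probability
$1-O(N^{-14})$, whenever $P\sub S$ is scattered and $d_S(x)\geq\alpha\gL$ for all
$x\in S\sm P$, we have
\[
\viol(f)\geq\delta\gL\dist(f)\quad\text{for every function $f$ on $S\sm P$.}
\]
\end{lemma}

\noindent
The set $P$ will consist of the variables of unusually low degree.

\section{Tools}\label{Tools}

\subsection{Deviation and correlation}

The following inequalities are standard; see e.g.\ \cite[Chapter 2]{JLR}. If $W$
is a sum of independent variables taking values in $[0,a]$, and $\mu=\E W$, then
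for $t>0$
\begin{equation}\label{Chernoff}
\Pr(W\geq t)\leq(e\mu/t)^{t/a},\qquad \Pr(W\leq\mu/2)\leq e^{-\mu/(8a)}.
\end{equation}
Suppose instead that $W$ counts the members of a list $A_1,A_2,\ldots$ of subsets
of $X$ that lie in $X_q$. Let $\mu=\E W$ and
$\overline{\gD}=\sum q^{|A_i\cup A_j|}$, the sum over ordered pairs $(i,j)$,
including the diagonal, with $A_i\cap A_j\neq\0$. Janson's inequality says that
for $\alpha\in[0,1]$,
\begin{equation}\label{Janson}
\Pr(W\leq\alpha\mu)\leq\exp[-\rho(\alpha)\mu^2/\overline{\gD}],
\end{equation}
where $\rho(\alpha)=1-\alpha+\alpha\log\alpha\geq(1-\alpha)^2/2$ and $\rho(0)=1$.
Also, the probability that $X_q$ contains $l$ pairwise disjoint $A_i$'s is at
most $\mu^l/l!$.

Harris' inequality says that two events that are monotone in the $\lambda_x$'s
are positively correlated if they are monotone in the same direction, and
negatively correlated otherwise. We also need one instance of negative
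association \cite{DR}: if each $x$ is independently placed in at most one of
$S^1,\ldots,S^m$, and $E_i$ is a decreasing event determined by $S^i$, then
$\Pr(\bigcap E_i)\leq\prod\Pr(E_i)$.

The next statement is a standard strengthening of \eqref{Janson}.

\begin{prop}\label{Probust}
Let $\A$ be a family of $t$-subsets of $X$, where $t\in[k]$. Suppose that for
each $j\in[t]$, every $j$-set lies in at most $wq^{j-t}$ members of $\A$, and set
$\mu=|\A|(q/2)^t$. The probability that for some $U$ with $|U|\leq u$ the set
$X_q\sm U$ contains at most $\mu/2$ members of $\A$ is at most
$2^u\exp[-\mu/(2^{k+3}w)]$.
\end{prop}

\begin{proof}
If there is such a $U$, then $(X_q)_{1/2}$ misses it with probability at least
$2^{-u}$. But $(X_q)_{1/2}$ is distributed as $X_{q/2}$, for which
$\overline{\gD}\leq2^kw\mu$. Now use \eqref{Janson}.
\end{proof}

In a $(K,\tau)$-bounded system with $q\geq\tau$, we may apply this to the link of
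$x$, with $w=K(\tau/q)\gL(q)$. With $c=2^{-2k-2}/K$, the result is
\begin{equation}\label{link}
\Pr\big(\exists U:\ |U|\leq u,\ d_{X_q\sm U}(x)<2^{-k}\gL(q)\big)
\leq2^ue^{-cq/\tau}.
\end{equation}

\subsection{Degrees}

In this subsection the system is strictly balanced, and so $(K,\tau)$-bounded.
From \eqref{balanced} we have $1\leq\gD_{k-1}\leq N^{-\gamma}/\tau$ and
$D\leq N\gD_2\leq N^{1-\gamma}\tau D$, so $N^{\gamma-1}\leq\tau\leq N^{-\gamma}$.
Then \eqref{pstar} gives $(\gamma/K)\log N\leq\gL(p^*)\leq\log N$, and so
\begin{equation}\label{range}
(\gamma/K)\log N\leq\gL_x(p^*)\leq K\log N\qquad\forall\, x.
\end{equation}
We will also use
\begin{equation}\label{codeg}
\gD_j\pb^{\,k-j}\leq N^{-\gamma}\log^{3k}N\qquad(2\leq j\leq k-1).
\end{equation}
Call distinct $x,y$ \emph{twins} if their links have more than $N^{-\gamma/2}D$
common members. A $(k-1)$-set belongs to at most $\gD_{k-1}$ links, so
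\begin{equation}\label{twins}
\text{each variable has at most $KN^{-\gamma/2}/\tau$ twins.}
\end{equation}

\begin{prop}\label{Pdeg}
Let $\tau\leq p\leq\pb$ and $\alpha\in[0,1)$, and let $E_x$ be the event
$\{d_{X_p}(x)\leq\alpha\gL_x(p)\}$. Then, uniformly in $x$ and $y$,
\[
\Pr(E_x)\leq(1+o(1))e^{-\rho(\alpha)\gL_x(p)},
\]
with asymptotic equality if $\alpha=0$; and if $x,y$ are distinct and not twins,
\[
\Pr(E_x\cap E_y)\leq(1+o(1))e^{-\rho(\alpha)(\gL_x(p)+\gL_y(p))}.
\]
\end{prop}

\begin{proof}
Apply \eqref{Janson} to the link of $x$, or to the two links listed together.
Here $\mu=N^{o(1)}$. Pairs sharing $j\in[k-2]$ elements contribute
$O(\mu\gD_{j+1}p^{k-1-j})=o(1)$ to $\overline{\gD}$, by \eqref{codeg}. Common
members of the two links contribute $O(N^{-\gamma/2}\gL(p))=o(1)$ off the
diagonal. Thus $\overline{\gD}=\mu+o(1)$ and $\mu^2/\overline{\gD}\geq\mu-o(1)$.
For $\alpha=0$, Harris' inequality gives
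$\Pr(E_x)\geq(1-p^{k-1})^{d(x)}\sim e^{-\gL_x(p)}$.
\end{proof}

\subsection{Counting submodules}

The next observation is what frees us from any dependence on $\gG$.

\begin{prop}\label{Pcount}
Let $\LL$ be a list of $M$ vectors in $R^s$, where $s\geq1$. If $R=\Z$, assume
each has $\ell_1$-norm at most $k^2$. Then sublists of $\LL$ generate at most
$(e(1+M/s))^{as}$ distinct submodules, where $a=\lceil1+2\log_2k\rceil$.
\end{prop}

\begin{proof}
It is enough to show that each such submodule is generated by at most $as$ members
of $\LL$. Choose a maximal linearly independent subset of the given sublist. Over
a field we are done. Over $\Z$, the lattice it generates has index at most
$k^{2s}$ in the set of integer points of its rational span, since the index is
the g.c.d.\ of the maximal minors, and these are bounded by Hadamard's inequality.
Each further generator that enlarges the lattice at least halves the index.
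\end{proof}

\section{Two simple points}\label{Simple}

\begin{proof}[Proof of Lemma~\ref{Liso}]
Let $\Phi(p)=\tau\sum_xe^{-\gL_x(p)}$ and $p_\pm=(1\pm\zeta)p^*$. By
\eqref{pstar} and \eqref{range},
\[
\Phi(p_+)\leq N^{-\zeta\gamma/K},\qquad\Phi(p_-)\geq N^{\zeta\gamma/K}.
\]
By Proposition~\ref{Pdeg}, the expected number of $x\in Z$ with
$d_{X_{p_+}}(x)=0$ is at most $(1+o(1))\Phi(p_+)\log^3N=o(1)$, and w.h.p.\
$d_Z(x)>0$ for all $x\in X$. So w.h.p.\ no variable is isolated for any
$p\geq p_+$.

Now let $p_0=\tau N^{-\zeta\gamma/(2K)}$, and let $W$ count the $x\in X_{p_0}$
with $d_{X_{p_-}}(x)=0$. Then $\E W\sim(p_0/\tau)\Phi(p_-)\to\infty$. Harris'
inequality, Proposition~\ref{Pdeg} and \eqref{twins} give
\[
\E W^2\leq(1+o(1))(\E W)^2+(1+p_0KN^{-\gamma/2}/\tau)\E W.
\]
So w.h.p.\ $W>0$, and then some variable is isolated throughout $[p_0,p_-]$.
Finally, the first variable to arrive fails to be isolated in $X_{p_0}$ with
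probability at most $K\gL(p_0)+o(1)=o(1)$, which takes care of $p\leq p_0$.
\end{proof}

\begin{proof}[Proof that Theorem~\ref{Tgeneral} and Lemmas~\ref{Lhost} and
\ref{Lsecond} imply Theorem~\ref{Tprecise}]
For $p\leq\pb$, the law of $X_p$ given $Z$ is that of $Z_{p/\pb}$.

We begin with (b). If $p\geq\pb$ it follows from Theorem~\ref{Tgeneral}.
Otherwise fix $\alpha\in(0,\gamma/K)$ with
$\rho(\alpha)(1+\zeta)^{k-1}\geq1+\zeta$. The expected number of $x\in Z$ with
$d_{X_p}(x)\leq\alpha\gL_x(p)$ is at most
$(1+o(1))\pb\sum_xe^{-(1+\zeta)\gL_x(p^*)}=o(1)$. So we may use
Lemma~\ref{Lsecond} with $P=\0$.

\medskip
For (a), fix $\alpha,\eta>0$ so small that
$\psi:=\rho(\alpha)(1-\eta)^{k-1}\geq1-\gamma/(4K^2)$, and set
$p_1=(1-\eta)p^*$. Call $x\in Z$ \emph{poor} if
$d_{X_{p_1}}(x)\leq\alpha\gL_x(p_1)$. We first show that
\begin{equation}\label{scatter}
\text{w.h.p.\ the set of poor variables is scattered.}
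\end{equation}
Write $\pi_x=e^{-\psi\gL_x(p^*)}$. By \eqref{pstar} and \eqref{range},
\[
\pb\sum_x\pi_x\leq N^{\gamma/(4K)+o(1)},\qquad\max_y\pi_y\leq N^{-\gamma/(2K)}.
\]
If \eqref{scatter} fails, then either there are two poor twins, or there are poor
$x\neq y$ that are not twins and intersecting (possibly equal) edges $e\ni x$,
$e'\ni y$ contained in $Z$. We bound both probabilities using Harris' inequality
and Proposition~\ref{Pdeg}. By \eqref{twins} the first is at most
$N^{-\gamma/2+o(1)}\pb\sum\pi_x=o(1)$. For the second, the sum of
$\pb^{\,|e\cup e'|}$ over the choices of $e,e',y$ for a given $x$ is at most
$\pb N^{o(1)}$. So the probability is at most
$N^{o(1)}\pb\sum\pi_x\cdot\max\pi_y=o(1)$, and we have \eqref{scatter}.

Define $p_2$ by $\gL(p_2)=2\log N$. By Proposition~\ref{Pdeg}, w.h.p.
\begin{equation}\label{allcovered}
d_{X_{p_2}}(x)>0\qquad\forall\, x\in X.
\end{equation}
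Apply Lemma~\ref{Lsecond}, with a small enough constant for its $\alpha$, at every
multiple of $N^{-3}$ in $[p_1/2,2p_2]$. W.h.p.\ its conclusion holds at all of
these points, and no two $\lambda_x$'s are within $N^{-3}$ of each other. Then
each $X_p$ with $p\in[p_1,p_2]$ equals $X_{p'}$ for one of these points $p'$.
Assume all this, together with (Z1)--(Z4), \eqref{scatter} and \eqref{allcovered}.

Let $S=X_p$ with $p\in[p_1,p_2]$, and let $P$ be the set of poor variables in $S$.
Each $x\in S\sm P$ has $d_S(x)\geq\alpha\gL(p_1)=\Omega(\gL(2p_2))$. So any
solution $f$ on $S$ agrees on $S\sm P$ with a global solution $g$. If $x\in P$ is
not isolated, then it lies in an edge whose other elements are in $S\sm P$, and
\eqref{once} gives $f(x)=g(x)$. For $p>p_2$, a solution on $X_p$ agrees with a
global solution on $X_{p_2}$, by the case just treated and \eqref{allcovered}.
It then agrees with it on all of $X_p$, by \eqref{allcovered} and \eqref{once}.

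For uniqueness it is enough to show that a global solution $g$ vanishing at the
non-poor elements of $X_{p_1}$ is zero. The link of a non-poor $x\in Z$ has more
than $L$ members in $X_{p_1}$, and at most $L$ of these contain a poor variable;
so $g(x)=0$. The neighbors of a poor $x$ are not poor, so (Z1) gives $g=0$ on $Z$,
and then on $X$.
\end{proof}

\section{Proof of Lemma~\ref{Lcore}}\label{PCore}

\emph{Preview.} We split $X_p$ into a small part $S_0$ and a large part $S_1$.
From the values of $f$ on $S_0$ we guess a function $\varphi$ on all of $X$, and
the guess is nearly always right on $X_p$. There are infinitely many possible
$\varphi$'s, but each is the image of one of a few universal ones, which depend
only on $S_0$. We can therefore expect $S_1$ to be a fair sample for all of these.
Then $\varphi$ has few violations in the whole system, and \eqref{testable}
produces a global solution close to $f$.

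\medskip
Throughout, $\eps$ is small in terms of $k$ and $K$, and implied constants depend
only on $k$ and $K$. Generate $S=X_p$ as $S_0\cup S_1$, where $S_0$ and $S_1$ are
independent copies of $X_{\theta p}$ and $X_q$, and $(1-\theta p)(1-q)=1-p$. Then
$p/2\leq q\leq p$, and given $S$ the law of $S_0$ is that of $S_\theta$.

\mn
\emph{Decoding.} For each $x\in X$ with $d_{S_0}(x)\geq\alpha\gL\theta^{k-1}$,
choose $e_x$ uniformly from the edges $e\ni x$ with $e\sm\{x\}\sub S_0$,
independently of $S_1$. Fix one equation on each edge. For a function $h$ on $S_0$
let $\hat h(x)$ be the value at $x$ which, together with the values of $h$ on
$e_x\sm\{x\}$, satisfies the fixed equation on $e_x$. If $e_x$ is undefined set
$\hat h(x)=0$. Thus $\hat h$ is a function on $X$, and each $\hat h(x)$ is a linear
form in at most $k-1$ values of $h$.

For each bad $S$ fix a witness $f:S\to\gG$, depending only on $S$, with support
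$B$. Set
\[
h=f|_{S_0},\quad B_0=B\cap S_0,\quad\varphi=\hat h,\quad
U=\{x\in S:\varphi(x)\neq f(x)\}.
\]
If $x\in U$ then either $x\in B$ and $e_x$ is undefined, or $f$ violates $e_x$.
For an edge $e\sub S$ and $x\in e$ we have
$\Pr(e_x=e\mid S)\leq\theta^{k-1}/(\alpha\gL\theta^{k-1})$. So (a) and (b) give
\[
\E[|U|\mid S]\leq\eps b+k\viol(f)/(\alpha\gL)\leq(k+1)\eps b.
\]
By Markov's inequality and (c), given any bad $S$, with probability at least $1/2$
\begin{equation}\label{good}
B_0\in\F,\qquad|B_0|\leq8\theta b,\qquad|U|\leq u:=8(k+1)\eps b.
\end{equation}
It is thus enough to show
\begin{equation}\label{ets}
\Pr(\text{$S$ is bad and \eqref{good} holds})\leq3e^{-\eps b}+N^{-15}.
\end{equation}

\mn
\emph{Global solutions on $S_0$.} For $x\in X$, the sum
$\sum_{y\in S_0\sm\{x\}}d(x,y)$ has mean at most $kK\eps pD$, and its terms are at
most $\eps pD/\log N$. By \eqref{Chernoff}, with probability at least
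$1-N^{-15}$ each of these sums is at most $8kK\eps pD$. Suppose this is so, and
let $g$ be a global solution. By \eqref{once}, each $y\in\supp g$ has
$\sum_{x\in\supp g\sm\{y\}}d(x,y)\geq D$. Summing over $y\in S_0\cap\supp g$ gives
\begin{equation}\label{S0}
|S_0\cap\supp g|\leq8kK\eps p\,|\supp g|.
\end{equation}

\mn
\emph{Candidates.} Now condition on $S_0$ and the $e_x$'s. For $A\sub S_0$,
consider functions $h'$ on $S_0$ that vanish outside $A$. Each value
$\hat{h'}(x)$, and the left side of each equation of the system evaluated at
$\hat{h'}$, is a linear form in $(h'(y):y\in A)$, that is, a vector in $R^A$. Let
$\LL(A)$ list those of these forms that are nonzero. At most $kKD|A|$ variables
share an edge with an element of $A$, and each appears in at most $K^2D$
equations. So $|\LL(A)|\leq2kK^3D^2|A|$. If $R=\Z$, the forms have $\ell_1$-norm at
most $k^2$.

A \emph{candidate} is a pair $(A,Q)$, where $A\in\F$, $A\sub S_0$,
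$|A|\leq8\theta b$, and $Q\sub R^A$ is generated by a sublist of $\LL(A)$. By
Proposition~\ref{Pcount} the number of candidates is at most
\begin{equation}\label{ncand}
|\F|\exp[O(\theta b\log(3D))]=\exp[O(\eps b)].
\end{equation}
Given a candidate, let $h^*:S_0\to R^A/Q$ be the natural map on $A$ and zero
elsewhere, and set $\varphi^*=\widehat{h^*}$. By \eqref{testable} we may fix a
global solution $g^*:X\to R^A/Q$ for which
$Y:=\{x\in X:\varphi^*(x)\neq g^*(x)\}$ has size at most $K\viol(\varphi^*)/D$.
None of this depends on $S_1$.

With $\beta=1/(100K)$, say $S_1$ is \emph{fair} to the candidate if the following
hold.
\begin{itemize}
\item[(i)] If $|\supp\varphi^*|\geq16b/p$, then $|S_1\cap\supp\varphi^*|>2b$.
\item[(ii)] If $\viol(\varphi^*)\geq\beta bD/p$, then for each $U'$ with
$|U'|\leq u$, the set $S_1\sm U'$ contains more than $\eps\gL b$ edges violated by
$\varphi^*$.
\item[(iii)] If $|Y|\leq b/(100p)$, then $|S_1\cap Y|\leq b/4$.
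\end{itemize}
By \eqref{Chernoff}, each of (i) and (iii) fails with probability at most
$e^{-b/2}$. For (ii), apply Proposition~\ref{Probust} to the violated edges, with
$w=K\gL$ and $\mu\geq4^{-k}\beta\gL b\geq2\eps\gL b$. The failure probability is at
most $2^u\exp[-2^{-3k-3}\beta b/K]$. In view of \eqref{ncand}, for small enough
$\eps$ the set $S_1$ is fair to all candidates with probability at least
$1-3e^{-\eps b}$.

\mn
\emph{The contradiction.} To get \eqref{ets}, we show that we cannot have all of
the following: $S$ is bad, \eqref{good} holds, \eqref{S0} holds for all global
solutions, and $S_1$ is fair to all candidates. Suppose we do. Take the candidate
$(B_0,Q)$, where $Q$ is generated by the members of $\LL(B_0)$ that vanish at $h$.
There is a homomorphism $\pi:R^{B_0}/Q\to\gG$ with $h=\pi\circ h^*$, and so
$\varphi=\pi\circ\varphi^*$. A member of $\LL(B_0)$ vanishes at $h^*$ if and only
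if it vanishes at $h$. Hence
\[
\text{$\varphi$ and $\varphi^*$ have the same support and violate the same edges.}
\]

Since $|S_1\cap\supp\varphi|\leq b+u\leq2b$, (i) gives $|\supp\varphi|<16b/p$. An
edge in $S_1\sm U$ that is violated by $\varphi$ is also violated by $f$, so (a) and
(ii) give $\viol(\varphi^*)<\beta bD/p$. Thus $|Y|\leq b/(100p)$, and by (iii)
$|S_1\cap Y|\leq b/4$.

The global solution $g=\pi\circ g^*$ agrees with $\varphi$ outside $Y$. In
particular $|\supp g|\leq17b/p$, so \eqref{S0} gives
$|S_0\cap\supp g|\leq136kK\eps b$. Now $f$ and $g$ agree at every point of $S$
outside
\[
U\cup(S_1\cap Y)\cup B_0\cup(S_0\cap\supp g).
\]
This set has size at most $b/4+O(\eps b)<b$, contradicting $\dist(f)=b$.\qed

\section{Proof of Theorem~\ref{Tgeneral}}\label{PGeneral}

Let $\eps$ be as in Lemma~\ref{Lcore}, and set $\alpha=2^{-k}$, $\gL=\gL(p)$ and
$S=X_p$. We show that if $C$ is large then w.h.p.\ every reduced $f$ on $S$, with
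support $B$ of size $b$ say, has $\viol(f)\geq\alpha\eps\gL b$.

By \eqref{link}, w.h.p.\ $d_{S\sm U}(x)\geq\alpha\gL$ for all $x$ and all $U$ with
$|U|\leq\log N$. Taking $U=B$ and using \eqref{once} settles the case
$b\leq\log N$.

For larger $b$ we use Lemma~\ref{Lcore}. Our system is $(K,p)$-bounded, and
$\gD_2\log N\leq K\tau D\log N\leq\eps pD$. Take $\theta=1/m$ with
$m=\lceil C_1\log N\rceil$, and let $\F$ consist of all sets of size at most
$4\theta b$. Since $D\leq N^k$, a large enough $C_1=C_1(k,K)$ gives
$\theta\leq\eps/\log(3D)$ and $|\F|\leq(N+1)^{4\theta b}\leq e^{\eps b}$. Condition
(c) holds by Markov's inequality.

It remains to see that w.h.p.\ the inequality in (b) holds for every $x\in X$.
Assign the elements of $S$ uniformly and independently to parts $S^1,\ldots,S^m$.
Each part is distributed as $X_{\theta p}$, and, given $S$, as $S_\theta$. Let
$E_x$ be the event that $d_{S^i}(x)<\alpha\gL\theta^{k-1}$ for at least $\eps m/2$
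values of $i$. By \eqref{link} and negative association, for $C$ large in terms of
$C_1$,
\[
\Pr(E_x)\leq2^m\exp[-c\eps p/(2\tau)]\leq N^{-3}.
\]
The probability in (b) is the conditional expectation, given $S$, of the fraction
of such $i$, so it is at most $\eps/2+\Pr(E_x\mid S)$. By Markov's inequality this
is w.h.p.\ at most $\eps$ for all $x$.

The theorem follows, since
$\sum_{\log N<b\leq N}(6e^{-\eps b}+2N^{-15})=o(1)$.\qed

\section{Proof of Lemma~\ref{Lhost}}\label{PHost}

Theorem~\ref{Tgeneral} gives (Z4), and \eqref{link} gives the lower bound in (Z1).

A \emph{chain} is a sequence of edges contained in $Z$ in which each edge after the
first meets, but is not contained in, the union of its predecessors. Such an edge
is a \emph{loose} step if it meets that union once, and a \emph{tight} step
otherwise. Consider the expected number of chains of length at most
$2\sqrt{\log N}$. The first edge contributes a factor at most $NK\gL(\pb)$, each
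loose step a factor $\log^{O(1)}N$, and, by \eqref{codeg}, each tight step a factor
$N^{-\gamma}\log^{O(1)}N$. So the expected number with at least
$M:=\lceil2/\gamma\rceil$ tight steps is at most $N^{1-\gamma M+o(1)}=o(1)$. Assume
there are none.

Among the edges in $Z$ through a given pair, a maximal chain has length at most
$M$, since all its steps are tight. Its union contains all these edges, so there
are at most $L_0:=(kM)^k$ of them. This is (Z2). It follows that the link of any
$x\in Z$ has at least $d_Z(x)/(kL_0)$ pairwise disjoint members in $Z$. The
probability that it has $\lceil10K\gL(\pb)\rceil$ such members is at most
$e^{-10\gL(\pb)}=o(1/N)$, which completes (Z1).

For (Z3) we may assume that $B$ is connected and $|B|\geq2$. Build a chain,
starting with an edge that meets $B$ twice. Take a tight step whenever one is
available. If there is none and $B$ is not yet covered, add an edge containing a
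covered and an uncovered element of $B$; this step is loose. The process stops
after fewer than $M$ tight and at most $|B|$ loose steps. Its union $T$ has size
$O(|B|)$ and contains every edge in $Z$ that meets $B$ at least twice.

We count the edges in $T$ according to the step at which they become covered. An
edge that becomes covered at a tight step contains one of the new variables, so by
(Z2) there are $O(|T|)$ such edges. An edge that becomes covered at a loose step
had at most one covered variable before it, since no tight step was available. It
therefore contains all $k-1\geq2$ new variables, and there are at most $L_0$ such
edges. So $T$ contains $O(|B|)$ edges, which gives (Z3).\qed

\section{Proof of Lemma~\ref{Lsecond}}\label{PSecond}

We will apply Lemma~\ref{Lcore} to the system induced on $Z$, with sampling
probability $\sigma=p/\pb\geq\log^{-3}N$. The minimum degree $D'$ of this system
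lies between $2^{-k}\gL(\pb)$ and $L\gL(\pb)$, and $\gL(\pb)=\log^{3(k-1)}N$. By
(Z4), the solutions on $Z$ are exactly the restrictions of global solutions, so
``$\dist$'' and ``reduced'' mean the same for both systems. By (Z1), (Z2) and (Z4),
the induced system is $K'$-testable and $(K',\sigma)$-bounded, with
$K'=\max\{K,2^kL^2\}$. Let $\eps$ be given by Lemma~\ref{Lcore} for $k$ and $K'$.
The condition on $\gD_2$ holds because $\sigma D'\geq2^{-k}\log^3N$. Set
\[
\gL'=D'\sigma^{k-1}\in[2^{-k}\gL,L\gL],\quad
\alpha'=\frac{\alpha}{2kL^2},\quad\delta=2^{-k-1}\alpha'\eps,\quad
\theta=(\log\log N)^{-2},
\]
and note that $\theta\leq\eps/\log(3D')$.

Call a subset of $Z$ \emph{linked} if it is connected in the graph that joins
variables at distance at most 3 in the adjacency graph. Let $\F_b$ consist of all
subsets of linked sets of size at most $5\theta b$. A graph of maximum degree $\gD$
has at most $(e\gD)^s$ connected $s$-sets through a given vertex, and here
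$\gD=\log^{O(1)}N$. So for $b\geq\log^{4/3}N$,
\[
|\F_b|\leq N\exp[O(\theta b\log\log N)]\leq e^{\eps b}.
\]
By Lemma~\ref{Lcore}, with probability $1-O(N^{-14})$ the set $S$ is not bad (with
respect to $\alpha',\theta,b,\F_b$) for any such $b$. We show that it \emph{is} bad
for one of them if the conclusion of Lemma~\ref{Lsecond} fails.

\medskip
Suppose the conclusion fails for some $P$. Among reduced functions on $S\sm P$ with
$\viol(f)<\delta\gL|\supp f|$, choose one whose support $B$ has least size, say $b$.
Then
\begin{equation}\label{minimal}
\viol(f\cdot\mathbf{1}_{B'})\geq\delta\gL|B'|\qquad\forall\, B'\subsetneq B.
\end{equation}
Violations add over the components of $B$, so $B$ is connected. Since $P$ is
scattered, (Z2) shows that
\begin{equation}\label{fewP}
\text{each $y\in B$ lies in at most $L$ edges in $S$ that meet $P$.}
\end{equation}

Let $y\in B$. It lies in $d\geq\alpha\gL-L$ edges contained in $S\sm P$, of which,
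say, $a$ contain another element of $B$. Changing $f(y)$ to zero repairs the other
$d-a$ edges and spoils at most $a$. So \eqref{minimal} gives
$\delta\gL(b-1)<\delta\gL b-d+2a$, whence $a\geq\alpha\gL/4$. By (Z2),
\begin{equation}\label{mindeg}
\text{each $y\in B$ has at least $m:=\alpha\gL/(4L)=\Omega(\log N)$ neighbors in $B$.}
\end{equation}
A random subset of $B$ of size $s=\lfloor\sqrt{\log N}\rfloor$ thus contains on
average at least $ms(s-1)/(2b)$ adjacent pairs. Now (Z3) gives
$b\geq m(s-1)/(2L)\geq\log^{4/3}N$.

Extend $f$ by zero to $S$. It is still reduced, and we check the three conditions of
Lemma~\ref{Lcore}.

(a) By \eqref{fewP}, the extension violates at most
$\delta\gL b+Lb\leq2\delta\gL b\leq\alpha'\eps\gL'b$ edges.

(b) By (Z2), the link of any $x\in B$ has at least $\alpha\gL/(kL)$ pairwise
disjoint members in $S$. The number of these lying in $S_\theta$ is binomial, with
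mean at least $2\alpha'\gL'\theta^{k-1}\to\infty$. So (b) follows from
\eqref{Chernoff}.

(c) A graph with $b$ vertices and minimum degree at least $m$ has a dominating set
of size at most $b(1+\log(m+1))/(m+1)$ \cite[Theorem 1.2.2]{AS}. So by
\eqref{mindeg}, some $W\sub B$ with $|W|\leq\theta b$ dominates $B$. Since $B$ is
connected, every set between $W$ and $B$ is linked. With probability at least $3/4$
we have $|W\cup B_\theta|\leq5\theta b$, and then $B_\theta\in\F_b$.\qed

\section{Proofs of the corollaries}\label{PCors}

In each case $\HH$ is regular, and we have only to check codegrees and testability.

\begin{proof}[Proof of Corollary~\ref{CH}]
Let $X=\binom{[n]}{r}$, $v=v_H$ and $k=e_H$. The edges of $\HH$ are the copies of
$H$, each carrying the equation that says $f$ sums to zero on it. Then
$D\asymp n^{v-r}$, and a copy of a subgraph $F\sub H$ without isolated vertices lies
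in $O(n^{v-v_F})$ copies of $H$. So the system is $(O(1),n^{-1/m_r(H)})$-bounded,
and it is strictly balanced if $H$ is strictly $r$-balanced and $k\geq3$.

We claim that for large $n$ the system is $O(1)$-testable, and that
$\langle X\rangle$ is the set of $H$-divisible vectors. The corollary then follows
from Theorems~\ref{Tmain} and \ref{Tgeneral}: use Proposition~\ref{Pdual} for
$H$-completeness, and $\gG=\mathbb{F}_2$ for $\mathcal{T}_H$. The second half of the
claim is Wilson's theorem. We reprove it, using the standard sets of Frankl
\cite{Frankl} and Bier \cite{Bier}, since we need a local version.

Let $m=v+r$ and $n\geq m$. Call $J=\{j_1<\cdots<j_t\}\sub[n]$ \emph{standard} if
$t\leq r$ and $j_i\geq2i$ for all $i$. By the ballot theorem there are
$\binom nt-\binom n{t-1}$ standard $t$-sets, so $\binom nr$ standard sets in all.
Order them by increasing size, and within a size by decreasing sum. For $a\in\Z^X$
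set $\Psi(a)=(\deg_J(a):J\text{ standard})$.

For a standard $J$ we can choose distinct $j_i'\notin J$ with $j_i'<j_i$. Let $T_J$
be the operator $\prod_i(1-(j_i\,j_i'))$ on $\Z^X$, where $(j_i\,j_i')$ is a
transposition. If $I$ precedes $J$ then one of these transpositions fixes $I$, so
$\deg_I(T_Ja)=0$. If $a$ is supported on sets avoiding the $j_i'$, then
$\deg_J(T_Ja)=\deg_J(a)$.

First take $a$ to be a single $r$-set containing $J$ and avoiding the $j_i'$. The
vectors $\Psi(T_Ja)$ form a unitriangular matrix, so $\Psi$ is onto, and hence an
isomorphism. Next take $a$ to be an integer combination of copies of $H$ avoiding the
$j_i'$, with $\deg_J(a)=c_{|J|}$. The vectors $\Psi(T_Ja)$ are now triangular with
diagonal entries $c_{|J|}$, and they lie in $\bigoplus_Jc_{|J|}\Z$, so they generate
it. Since $\Psi$ maps every $H$-divisible vector into this lattice,
$\langle X\rangle$ is the set of $H$-divisible vectors. Moreover, if $(b_J)$ is the
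basis of $\Z^X$ dual to $(\deg_J)$, then
\begin{equation}\label{basis}
\text{$\langle X\rangle$ is generated by the vectors $c_{|J|}b_J$.}
\end{equation}

The same discussion applies to the ordered set $W=J\cup[m]$ in place of $[n]$. Since
$m\geq2r$, a subset of $W$ is standard in $W$ if and only if it is standard in
$[n]$, so we get the same $b_J$. Hence $c_{|J|}b_J$ is an integer combination of
copies of $H$ inside $J\cup[m]$.

Now view $f:X\to\gG$ as a homomorphism on $\Z^X$. Define $g$ by $g(b_J)=f(b_J)$ if
$c_{|J|}f(b_J)=0$, and $g(b_J)=0$ otherwise. By \eqref{basis}, $g$ is a global
solution. Each $x\in X$ is the sum of the $b_J$ over standard $J\sub x$, so
$g(x)=f(x)$ unless $f$ violates a copy of $H$ inside $x\cup[m]$. Finally, relabel the
vertices at random before defining $g$, and choose $x$ at random. Then $x\cup[m]$ can
be enlarged to a uniformly random $(m+r)$-set, which contains on average
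$O(\viol(f)/n^v)$ violated copies. So $\dist(f)=O(n^{r-v}\viol(f))$, which is
\eqref{testable}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Chom}]
The equations say that the $d$-cochain $f$ has coboundary $\delta f=0$. Here
$k=d+2$, $D=n-d-1$ and $\gD_2=1$, so the system is strictly balanced. Testability is
the cone argument of \cite{LM,MW}. For a vertex $v$ and any cochain $f$, let
$f_v(\sigma)=f(v\sigma)$. Then $f-\delta(f_v)=(\delta f)_v$, and averaging over $v$
gives $\dist(f)\leq(d+2)\viol(f)/n$. Every $d$-cycle of the full simplex is a
boundary, so Theorem~\ref{Tmain} and Proposition~\ref{Pdual} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cpoly}]
The edges are the point sets of proper cubes, so $k=2^{d+1}$ and each edge carries at
most $2^k$ distinct equations. All but an $O(1/N)$ fraction of the $N^{d+2}$ cubes are
proper, so $D\asymp N^{d+1}$.

The cubes form a group under pointwise addition. We claim that its restriction to any
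$j$-set $\Omega\sub\{0,1\}^{d+1}$ has image of size at least $N^{1+\log_2j}$. To see
this, split $\Omega$ by a coordinate that is not constant on it. We may add any
constant on the smaller side without changing the larger side, so the claim follows by
induction. Thus $\gD_j=O(DN^{-\log_2j})$. By strict concavity,
$\log_2j>(j-1)(d+1)/(k-1)$ for $1<j<k$, so the system is strictly balanced.

Testability follows by self-correction, as in \cite{BLR,AKKLR}. Let $\xi$ be the
fraction of all cubes that $f$ does not kill, so $\xi=O(\viol(f)/(ND)+1/N)$. We may
assume $\xi$ is less than a small constant, since otherwise \eqref{testable} is
trivial. Set $f_h(x)=-\sum_{\omega\neq0}(-1)^{|\omega|}f(x+\omega\cdot h)$.

Fix $x$ and choose $h,h'$ uniformly and independently. In the array
$(x+\omega\cdot h+\omega'\cdot h')$, each row with $\omega\neq0$ and each column with
$\omega'\neq0$ is a uniform cube. If $f$ kills them all then $f_h(x)=f_{h'}(x)$. So
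there is a value $g(x)$ with $\Pr(f_h(x)=g(x))\geq1-2k\xi$, and $g$ differs from $f$ at
$b\leq2\xi N$ points.

Given a cube $c$, choose independent uniform cubes $c_1,\ldots,c_{d+1}$, and set
$h(\omega)=(c_i(\omega))_i$. With probability at least $1-k\xi-2k^2\xi>0$, $f$ kills
$c+\sum\omega_i'c_i$ for all $\omega'\neq0$, and
$f_{h(\omega)}(c(\omega))=g(c(\omega))$ for all $\omega$. It follows that $g$ kills
$c$. So $g$ is a polynomial of degree at most $d$.

Since $\gD_2=O(D/N)$ and $\xi$ is small, \eqref{once} gives
$\viol(f)=\viol(f-g)\geq b(D-b\gD_2)\geq bD/2$. This proves \eqref{testable}, and also
shows that the global solutions are the polynomials of degree at most $d$. Now apply
Theorem~\ref{Tmain}.
\end{proof}

\section{Proof of Proposition~\ref{Pcounter}}\label{PCounter}

In this section a \emph{clique} is a copy of $K_9$ (or its vertex set), and a
\emph{dumbbell} consists of two disjoint cliques and one edge, the \emph{bridge},
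joining them. Let $J$ be $K_9$ minus the edges of a triangle, so that all degrees of
$J$ are even. Let $H$ be the disjoint union of a dumbbell and $J$. It has 106 edges
and some odd degrees, so for large $n$, $\mathcal{C}_H(K_n)$ consists of all edge sets
of even size \cite[Theorem 1.5]{BK}. Thus $G\notin\mathcal{T}_H$ if some
$F\sub E(G)$ other than $\0$ and $E(G)$ meets every copy of $H$ in $G$ evenly. Let
$G=G_{n,p}$, where
\[
\mu:=\tbinom{n-1}{8}p^{36}=\log n+\tfrac12\log\log n,
\qquad\text{so that}\quad p=n^{-2/9+o(1)}.
\]

A copy of $J$ with exactly $j=2,\ldots,8$ vertices in a set $W$ has at least
$32,30,27,23,18,12,6$ edges (respectively) not inside $W$. Each of these numbers
exceeds $9(9-j)/2$. So for $|W|=O(1)$,
\begin{equation}\label{rare}
\E[\#\text{ copies of $J$ or $K_9$ with between 2 and 8 vertices in $W$}]
=n^{-\Omega(1)},
\end{equation}
even if we condition on $G[W]$. For $x\in W$, let $A(x,W)$ be the event that no clique
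meets $W$ exactly in $x$. It is independent of $G[W]$, and implies $A(x,W')$ for
$W'\supseteq W$. Since $n^{9-j}p^{36-\binom j2}=n^{-\Omega(1)}$ for $2\leq j\leq8$,
Janson's and Harris' inequalities give, for $|W|=O(1)$ and distinct $x,x'\in W$,
\[
\Pr(A(x,W))\sim e^{-\mu},\qquad\Pr(A(x,W)\cap A(x',W))\sim e^{-2\mu}.
\]

\mn
\emph{Failure of $\mathcal{T}_H$.} Let $Y$ count the pairs $(x,M)$ for which $M$ is a
clique, $x\in M$, and $A(x,M)$ holds. Then
$\E Y\sim n\mu e^{-\mu}\sim\sqrt{\log n}$. In $\E Y(Y-1)$, the pairs $(x,M)$,
$(x',M')$ with $M\cap M'=\0$ contribute at most $(1+o(1))(\E Y)^2$. Those with $M=M'$
or $|M\cap M'|=1$ must have $x\neq x'$, and contribute $n^{1+o(1)}e^{-2\mu}=o(1)$. The
rest contribute $o(1)$, by \eqref{rare}. So w.h.p.\ $Y>0$. By \eqref{rare} again,
w.h.p.\ no $M$ counted by $Y$ shares between 2 and 8 vertices with a copy of $J$ or
$K_9$.

Take such a pair $(x,M)$, and let $F$ be the set of eight edges of $M$ at $x$. The only
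clique containing $x$ is $M$, so no edge of $F$ is a bridge. Any clique or copy of $J$
that meets $F$ has vertex set $M$, and so meets $F$ evenly. Hence
$G\notin\mathcal{T}_H$.

\mn
\emph{The local conditions.} Since $ne^{-\mu}\to0$, w.h.p.\ every vertex is in a
clique. Suppose an edge $xy$ lies in no clique and is not a bridge. Then there are
intersecting cliques $M\ni x$ and $M'\ni y$, with $y\notin M$ and $x\notin M'$, such
that $A(x,M\cup M')$ holds. The expected number of such configurations is
$n^{1+o(1)}pe^{-\mu}=o(1)$. So w.h.p.\ every edge not in a clique is a bridge.

By \eqref{rare}, the twentieth moment of the number of cliques at a vertex is at most
$(\mu+O(1))^{20}$. So w.h.p.\ no vertex is in $n^{1/10}$ cliques, while all degrees are
about $np$. It follows that every vertex is an end of a bridge, and that for any
bounded set of vertices there is a dumbbell avoiding it. This gives $\mathcal{R}_H$.

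Finally, let $e\neq e'$ be edges. If $e$ lies in a clique $M$, choose a copy of $J$ in
$M$ that contains $e$ but not $e'$, and add a dumbbell avoiding $M\cup e'$. If $e$ lies
in no clique, use it as a bridge and take $J$ inside a further clique. In that copy of
$H$ every edge other than $e$ lies in a clique, so it omits $e'$ if $e'$ also lies in
no clique. Together these give $\mathcal{Q}_H$ and $\mathcal{S}_H$.\qed

\end{document}
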